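\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\RR{{\mathbb R}}
\def\Sphere{{\mathbb S}}
\def\mcN{{\mathcal N}}
\def\mcO{{\mathcal O}}
\def\mcF{{\mathcal F}}
\def\mcI{{\mathcal I}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\im}{im}
\newcommand\lr[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bproof{\noindent{\bf Proof.\;}}
\def\eproof{\hfill$\square$\medskip}

\begin{document}

\title{On stability of singularities of closed timelike maximal submanifolds in Minkowski spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
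\maketitle

\begin{abstract}
We show that, in every dimension and without symmetry, a relativistic membrane close to a round sphere becomes singular, passes through the collapse in a unique and stable way, and re-emerges as a smooth convex hypersurface. Generically the first singularity is a self-similar swallowtail. These results follow from a well-posedness theorem across all singularities which move faster than the waves on the membrane. For hypersurfaces we also show that singularities which move more slowly make the Cauchy problem ill-posed.
\end{abstract}

\section{Introduction}

This paper concerns timelike submanifolds of $\RR^{1+n}$ with zero mean curvature whose time slices are closed $d$-dimensional manifolds. They are known as relativistic strings when $d=1$ and as relativistic membranes when $d\ge2$.

Small perturbations of a plane stay smooth for all time \cite{Brendle,Lindblad,AAI}. Closed strings behave differently. Nguyen and Tian \cite{NT} proved that every closed string in $\RR^{1+2}$ becomes singular (see also \cite{Hoppe95}). They showed that the first singularity is generically a self-similar swallowtail, and they described how the resulting cusps travel. Jerrard, Novaga and Orlandi \cite{JNO} proved that closed strings in $\RR^{1+n}$ are generically smooth exactly when $n\ge4$. All of this rests on the orthogonal gauge \cite{BHNO}, in which a string solves the linear wave equation, so that its parametrization survives every singularity.

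For membranes the equation stays nonlinear, and it degenerates at a singularity. Eggers and Hoppe \cite{EH} and Eggers, Hoppe, Hynek and Suramlishvili \cite{EHHS} predicted, by expansions and numerics, that membranes also form swallowtails and behave there like wave fronts in optics. Recent simulations of collapsing domain walls \cite{BP} support this picture. The rigorous results on singular membranes that we know of assume rotational symmetry: see Wong \cite{Wong}, Bahouri, Marachli and Perelman \cite{BMP}, and \cite{Yan,CL}. Our goal is to remove the symmetry, to prove the predicted picture, and to find out when a membrane can be continued past a singularity.

Let $\Sigma$ be a closed connected oriented manifold of dimension $d\ge2$, with a fixed Riemannian metric and volume form $\omega$, and let $n\ge d+1$. For a time dependent map $x:\Sigma\to\RR^n$ write $v=x_t$, $dx$ for the spatial differential, and $g=\lr{dx}{dx}$. In the orthogonal gauge (see \cite{Hoppe}), the maximal submanifold equation for $(t,x)$ reads
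\begin{gather}
x_{tt}=m\dv\big(m\,(\cof g)\nabla x\big),\label{Eq}\\
\lr{v}{dx}=0,\qquad |v|^2+m^2\det g=1.\label{Gauge}
\end{gather}
Here $\cof g$ is the cofactor matrix and $m>0$ is independent of $t$. A \emph{membrane} is a smooth solution of \eqref{Eq}--\eqref{Gauge}. \emph{Cauchy data} are smooth triples $U=(m,x,v)$ on $\Sigma$ satisfying \eqref{Gauge}. They are \emph{regular} if $x$ is an immersion; regular data amount to an immersion and a normal velocity of length less than one. A point is \emph{singular} if $\ker dx\ne0$, or equivalently $|v|=1$. Every immersed, spatially closed timelike maximal submanifold can be put in this gauge without singular points, so singular points are not an artifact of the gauge.

The unit sphere at rest evolves as $x=r(t)\sigma$, $\sigma\in\Sphere^d$, where $r''=-d\,r^{2d-1}$. It collapses to a point at the times $T_i=(2i-1)\int_0^1(1-r^{2d})^{-1/2}dr$.

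\begin{theorem}\label{Main1}
Let $n=d+1$ and let $T>0$ differ from all $T_i$. There is an integer $l$ such that all regular data sufficiently $C^l$-close to the unit sphere at rest generate a unique membrane on $[0,T]$. Near each $T_i<T$ there is a nonempty closed interval, shrinking to $T_i$ as the perturbation tends to zero, during which every time slice is singular. At all other times the slice is an embedded strictly convex hypersurface.
\end{theorem}

This is a case of a general result. We call a singular point \emph{supersonic} if $\partial_kv\neq0$ for all $0\ne k\in\ker dx$ and if, when the kernel is a line,
\begin{equation}\label{Super}
|\partial_kv|^2>|\lr{\nabla^2x(k,k)}{\partial_kv}|,\qquad\text{where } m^2\cof g=k\otimes k.
\end{equation}
Data and membranes are called supersonic if all their singular points, if any, are. For hypersurfaces \eqref{Super} has a simple meaning. Let $J=m\det(dx,v/|v|)$ be the signed area element. Then \eqref{Super} says that $|\partial_tJ|>|\partial_kJ|$: the singular set moves through $\Sigma$ faster than the waves, whose velocities are $\pm k$. We call the point \emph{subsonic} if the kernel is a line and $|\partial_tJ|<|\partial_kJ|$.

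\begin{theorem}\label{Main2}
{\rm(a)} Supersonic Cauchy data generate a supersonic membrane on some interval $(-T,T)$. A supersonic membrane is the only smooth solution of \eqref{Eq} with its data.

{\rm(b)} Let $x$ be a supersonic membrane on $[0,T]$ with data $U$. For every $N$ there are $l,\delta,C$ such that all Cauchy data $U'$ with $\|U'-U\|_{C^l}\le\delta$ generate a supersonic membrane $x'$ on $[0,T]$, and
\begin{equation}\label{Lip}
\|x'-x\|_{C^N([0,T]\times\Sigma)}\le C\|U'-U\|_{C^l}.
\end{equation}
\end{theorem}

For hypersurfaces the threshold in \eqref{Super} is sharp.

\begin{theorem}\label{Main3}
Let $n=d+1$, and let $x$ be a membrane on $[0,t_1]$ with a subsonic point at $t=0$. However small $t_1>0$ is, there are no $l,\delta,C$ such that all Cauchy data $U'$ with $\|U'-U\|_{C^l}\le\delta$ generate a membrane on $[0,t_1]$ satisfying \eqref{Lip} with $N=2$.
\end{theorem}

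This instability has no counterpart for strings, because the unstable waves oscillate along the cuspidal edge. It is also invisible to the Cauchy--Kovalevskaya theorem, which solves \eqref{Eq} for analytic data whatever their singularities.

We turn to the shape of the singularities. For $n=d+1$, let $\mcF$ be the set of regular data whose solution reaches a first singular time $t_*$ as a smooth wave front: $x$ is smooth on $[0,t_*]\times\Sigma$, and $(x,v)(t_*)$ is an immersion. The set $\mcF$ contains a neighborhood of the round sphere. It also contains every closed oriented immersed hypersurface, provided it moves fast enough in a suitable direction (Corollary \ref{Fast}). Sets of data carry the $C^\infty$ topology.

\begin{theorem}\label{Main4}
Let $n=d+1$.

{\rm(a)} The set $\mcF$ is open, and its solutions continue beyond $t_*$ as supersonic membranes.

{\rm(b)} For data in an open dense subset of $\mcF$, there are finitely many singular points at time $t_*$. Near each of them the membrane is diffeomorphic to the product of a swallowtail with $\RR^{d-1}$, and it has the self-similar profile \eqref{Profile}.

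{\rm(c)} Let $d=2$. Among the regular data which generate supersonic membranes on $[0,T]$, a dense set produces only the wave front singularities $A_2$ (cuspidal edge), $A_3$ (swallowtail), $A_4$ and $D_4^\pm$.
\end{theorem}

The difficulty in Theorem \ref{Main2} is that \eqref{Eq} is only weakly hyperbolic. At a collapse all wave speeds vanish, and the linearized equation has first order terms which the energy does not control. We show that these terms cost only one factor of $1/\lambda$, where $\lambda$ is the smallest singular value of $dx$. We then absorb this factor with a weight built from the symmetric form $\lr{dx}{dv}$. No regularity of the singular set is needed. Frequency dependent energies for weakly hyperbolic equations go back to \cite{CJS}, and were combined with dyadic decompositions in \cite{CDR}. The constraint \eqref{Gauss} below was used to recover hyperbolicity for immersed membranes by Allen, Andersson and Restuccia \cite{AAR}. The proof of Theorem \ref{Main3} uses the rescaling method of Ivrii and Petkov \cite{IP}. Its unstable mode is a boosted form of the Nielsen--Olesen mode of Yang--Mills theory \cite{NO}.

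We do not decide whether \emph{every} closed hypersurface becomes singular, a question raised in \cite{Wong}, and we do not treat equality in \eqref{Super}. In the appendix we consider higher codimension. There we show that supersonic singularities are generically absent exactly when $n\ge2d+2$, which for $d=1$ is the threshold of \cite{JNO}.

\section{The membrane equation}

\subsection{The equations}\label{ssec:Eq}

For functions on $\Sigma$ put $\{f_1,\dots,f_d\}=m\,df_1\wedge\dots\wedge df_d/\omega$. The letters $I$ and $K$ denote increasing tuples in $\{1,\dots,n\}$ of lengths $d-1$ and $d-2$, and $x^I$, $x^K$ are the corresponding lists of components of $x$. Define vector fields
\[
X_If=\{x^I,f\},\qquad X_{Ki}f=\{x^K,x^i,f\},
\]
and write $|Xf|^2=\sum_I|X_If|^2$. Each $X_{Ki}$ is zero or one of the $\pm X_I$. The $X_I$ preserve the measure $\mu=\omega/m$, so they are derivations of the bracket. By the Cauchy--Binet formula, $\sum X_I\otimes X_I=m^2\cof g$. Thus \eqref{Eq} is
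\begin{equation}\label{Eq2}
x_{tt}=\mcN(x):=\sum_IX_IX_Ix.
\end{equation}
Put $J^2=m^2\det g$. Then $-\mcN$ is the $L^2(\mu)$-gradient of $\frac12\int J^2d\mu$.

Where $x$ is an immersion, $\mcN(x)$ is the sum of the normal vector $J^2\Delta_gx$ and the tangent vector $\frac12\nabla_gJ^2$. Hence $\lr{\mcN(x)}{dx}=\frac12dJ^2$, and this polynomial identity holds everywhere. Solutions of \eqref{Eq2} therefore satisfy
\begin{equation}\label{Prop}
\partial_t\lr{v}{dx}=\tfrac12d(|v|^2+J^2),\qquad \partial_t(|v|^2+J^2)=2\sum_IX_I\lr{v}{X_Ix}.
\end{equation}
In particular, the following consequence of \eqref{Gauge} is preserved in time:
\begin{equation}\label{Gauss}
\sum_idx^i\wedge dv^i=0.
\end{equation}
It says that the form $B(\xi,\xi')=\lr{\partial_\xi x}{\partial_{\xi'}v}$ is symmetric.

Our estimates use only \eqref{Gauss}. A \emph{state} is a smooth triple $(m,x,v)$ satisfying \eqref{Gauss}, with $m>0$ or $m\equiv0$. A \emph{solution} is a smooth solution of \eqref{Eq2} and \eqref{Gauss}. For $k\in\ker dx$, the symmetry of $B$ gives $\partial_kv\perp\im dx$. At a singular point the $X_I$ lie in $\ker dx$, and they vanish if the kernel is not a line. So the supersonic condition is equivalent to
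\begin{equation}\label{Super2}
|\partial_kv|^2>\Big(\sum_I\lr{\nabla^2x(X_I,k)}{\partial_kv}^2\Big)^{1/2}\quad\text{for all }0\ne k\in\ker dx.
\end{equation}
We take \eqref{Super2} as the definition for general states.

Suppose that \eqref{Gauge} holds. Then $|v|$ is maximal at a singular point, so $\nu=v/|v|$ satisfies $d\nu=dv$ there. Suppose also that $n=d+1$ and that the kernel is spanned by $k$, normalized as in \eqref{Super}. Both $\partial_kv$ and $\nabla^2x(k,k)$ are orthogonal to $v$. If $e$ is a unit vector orthogonal to $v$ and $\im dx$, it follows that
\begin{equation}\label{ab}
\partial_kv=\alpha e,\qquad \nabla^2x(k,k)\in\beta e+\im dx,\qquad(\partial_tJ,\partial_kJ)=\pm(\alpha,\beta).
\end{equation}
The point is supersonic if $|\alpha|>|\beta|$ and subsonic if $|\alpha|<|\beta|$.

\begin{lemma}\label{Classical}
If $(m,x_0,v_0)$ is a state, $m>0$ and $x_0$ is an immersion, then a solution with these data exists for a short time.
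\end{lemma}

\bproof We use the classical local theory (see \cite{Milbredt}): a spacelike submanifold of Minkowski spacetime and a timelike normal field along it determine a unique germ of a timelike maximal submanifold.

On a small ball in $\Sigma$ choose $y_0$ with $dy_0=\lr{v_0}{dx_0}$, and let $y_1=\frac12(|v_0|^2+J^2)$. For the metric $-2\,dt\,dy+|dx|^2$ on $\RR^{n+2}$, the immersion $(0,y_0,x_0)$ is spacelike, and $(1,y_1,v_0)$ is normal to it with square length $-J^2<0$. Parametrize the resulting maximal submanifold by $t$ and the curves orthogonal to the level sets of $t$. Its metric is $-a^2dt^2+g$, with $a=|J|$ initially. The equation $\Box t=0$ gives $a=m\sqrt{\det g}$, and then $\Box x=0$ is \eqref{Eq}. Changing $y_0$ by a constant is a translation, so by uniqueness the local maps $x$ fit together.
\eproof

\subsection{The linearized operator}

Let $x$ be a solution and put $Lw=w_{tt}-\mcN'(x)w$. Varying each entry of the double bracket gives
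\[
(\mcN'(x)w)^i=\sum_IX_IX_Iw^i-\sum_{K,j}X_{Kj}X_{Ki}w^j+\sum_{K,j}\{x^K,w^j,X_{Kj}x^i\}.
\]
By the derivation property, $[X_{Kj},X_{Ki}]=\{x^K,X_{Kj}x^i,\cdot\}$. With $q_K(w)=\sum_jX_{Kj}w^j$, we obtain
\begin{equation}\label{L}
(Lw)^i=w^i_{tt}-\sum_IX_IX_Iw^i+\sum_KX_{Ki}\,q_K(w)+2\sum_{K,j}\{x^K,X_{Kj}x^i,w^j\}.
\end{equation}
Linearizing \eqref{Gauss} and taking the wedge product with $dx^K$ leads to the operators
\begin{equation}\label{Gamma}
\Gamma_Kw=\sum_i\big(X_{Ki}w^i_t-\{x^K,v^i,w^i\}\big).
\end{equation}
We write $\Gamma=(\Gamma_K)$, and $\lambda$ for the smallest singular value of $dx$.

\begin{lemma}\label{Pointwise}
Let $u$ be $\RR^n$-valued, let $f,\psi$ be real valued, and let $\epsilon>0$. Then
\begin{gather}
|\{x^K,f,u\}|\le C|df|\,\frac{|Xu|+\epsilon|du|}{\lambda+\epsilon},\label{Levi}\\
\Big|\sum_I(X_I\psi)\lr{u_t}{X_Iu}-\sum_{K,i}(X_{Ki}\psi)\,q_K(u)\,u^i_t\Big|\le|X\psi|\,|u_t|\,|Xu|,\label{Flux}
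\end{gather}
where $C$ depends only on bounds for $m$ and $dx$.
\end{lemma}

\bproof If $\lambda\le\epsilon$, then \eqref{Levi} is trivial. Otherwise $df=\sum a_i\,dx^i$ with $|a|\le|df|/\lambda$, and $\{x^K,f,u\}=\sum a_iX_{Ki}u$.

By continuity it suffices to prove \eqref{Flux} when $dx$ is injective. Rotate $\RR^n$ so that $dx^i=0$ for $i>d$ at the point, and let $\partial_1,\dots,\partial_d$ be dual to $dx^1,\dots,dx^d$. The nonzero $X_I$ are $\pm J\partial_a$. The second sum in \eqref{Flux} equals $J^2\sum_{a,b\le d}\partial_a\psi\,u_t^b(\partial_au^b-\partial_bu^a)$. So the difference of the two sums is
\[
J^2\sum_{a\le d}\partial_a\psi\Big(\sum_{b\le d}u^b_t\,\partial_bu^a+\sum_{i>d}u^i_t\,\partial_au^i\Big),
\]
and the Cauchy--Schwarz inequality finishes the proof.
\eproof

\section{Evolution through supersonic singularities}

In this section we prove Theorems \ref{Main2} and \ref{Main1}. Fix a supersonic state $\bar U$, and put $\tau_j=\lambda+2^{-j}$ for $j\ge0$.

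\subsection{The weights}

\begin{lemma}\label{Weights}
There are a bounded $C^3$-neighborhood $\mcO$ of $\bar U$, consisting of supersonic states, and constants $c,C>0$ with the following property. For every solution on $[0,T]$, $T\le1$, whose states lie in $\mcO$, there are smooth functions $\psi_j$ such that
\begin{gather}
\partial_t\psi_j-|X\psi_j|\ge c/\tau_j,\qquad|\psi_j|\le C(j+1),\label{W1}\\
|\psi_j(t,\sigma)-\psi_{j'}(t,\sigma')|\le C|j-j'|+C\log\big(2+2^j\dist(\sigma,\sigma')\big).\label{W2}
\end{gather}
\end{lemma}

\bproof Fix $p\in\Sigma$. For the state $\bar U$ at $p$, the kernel of $B$ contains $\ker dx$. For large $\kappa$, the form
\[
B_\kappa=B+\kappa g
\]
is positive definite on a complement of $\ker dx$, so its kernel is exactly $\ker dx$. Fix such a $\kappa$, and regard $B_\kappa$ as a self-adjoint endomorphism of $T\Sigma$.

When $v_t$ is replaced by $\mcN(x)$, the form $\partial_tB_\kappa$ depends continuously on the state in $C^3$. For $k\in\ker dx$ we have
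\[
\partial_tB_\kappa(k,k)=|\partial_kv|^2,\qquad(\nabla_{X_I}B_\kappa)(k,k)=\lr{\nabla^2x(X_I,k)}{\partial_kv}.
\]
By \eqref{Super2} and compactness, there is $c>0$ such that, near $p$ and for states near $\bar U$,
\begin{equation}\label{Cross}
\partial_tB_\kappa(\xi,\xi)-\Big(\sum_I(\nabla_{X_I}B_\kappa)(\xi,\xi)^2\Big)^{1/2}\ge c\quad\text{if }|\xi|=1,\ |B_\kappa\xi|\le c.
\end{equation}
In particular these states are supersonic near $p$.

Set $\Lambda_j=\tr\arsinh(2^jB_\kappa)$, a smooth function. Let $b_i$ and $\xi_i$ be the eigenvalues and orthonormal eigenvectors of $B_\kappa$. For any vector $Z$,
\[
Z\Lambda_j=\sum_i(b_i^2+4^{-j})^{-1/2}\,(\nabla_ZB_\kappa)(\xi_i,\xi_i).
\]
The terms with $|b_i|>c$ are bounded, and \eqref{Cross} applies to the others. Moreover $\min|b_i|\le C\lambda$, since $|B_\kappa\xi|\le C|\partial_\xi x|$. Hence, near $p$,
\[
\partial_t\Lambda_j-|X\Lambda_j|\ge c'/\tau_j-C,\qquad|\Lambda_j|\le C(j+1).
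\]
The functions $\Lambda_j$ satisfy \eqref{W2}. Indeed, the ordered eigenvalues are Lipschitz, $|\arsinh a-\arsinh a'|\le2\log(1+|a-a'|)$, and $|\arsinh2a-\arsinh a|\le\log2$.

Cover $\Sigma$ by finitely many such neighborhoods, take a subordinate partition of unity $\chi_p$, and put
\[
\psi_j=\sum_p\chi_p\Lambda^{(p)}_j+C'(j+1)t.
\]
Derivatives of the $\chi_p$ contribute $O(j+1)$ to $X\psi_j$, so \eqref{W1} holds for large $C'$. Property \eqref{W2} persists because $(j+1)r\le C\log(2+2^jr)$ for bounded $r\geq 0$.
\eproof

\subsection{The linear estimate}

Let $\sum_{j\ge0}P_j=1$ be the Littlewood--Paley decomposition defined by the Laplacian of $\Sigma$. Let $\tilde P_j$ be slightly wider spectral cutoffs with $\tilde P_jP_j=P_j$. Call a sequence of operators $R_j$ \emph{dyadic} if, for every real $r$, the sequence $2^{jr}R_j$ is bounded in the pseudodifferential class $\Psi^r_{1,0}(\Sigma)$. The sequences $P_j$ and $\tilde P_j$ are dyadic \cite[Ch.~XII]{Taylor}. By the symbolic calculus, if $R_j$ is dyadic, $b$ is a function and $Z$ a vector field, then $R_jb$, $2^{-j}ZR_j$ and $[Z,R_j]$ are dyadic.

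\begin{lemma}\label{Schur}
Let $\rho_j$ be positive functions with
\[
\rho_j(\sigma)\le a\,2^{a|j-j'|}\big(1+2^j\dist(\sigma,\sigma')\big)^a\rho_{j'}(\sigma'),
\]
and let $R_j$ be dyadic. Then $\sum_j\|\rho_jR_jf\|_{L^2}^2\le C\sum_j\|\rho_jP_jf\|_{L^2}^2$. The constant depends on $a$ and on finitely many seminorms of $(R_j)$, whose number depends only on $a$.
\end{lemma}

\bproof The local symbols of a dyadic sequence have $\alpha$-th frequency derivatives bounded by $C2^{-j|\alpha|}(1+2^{-j}|\xi|)^{-d-1}$. Hence its kernels are bounded by $C_N2^{jd}(1+2^j\dist)^{-N}$ for every $N$. The sequence $2^{N|j-j'|}R_j\tilde P_{j'}$ is dyadic in $j$, uniformly in $j'$. Taking $N>a+d+1$, Schur's test shows that $\rho_jR_j\tilde P_{j'}\rho_{j'}^{-1}$ has norm at most $C2^{-|j-j'|}$ on $L^2$. Now write $f=\sum\tilde P_{j'}P_{j'}f$ and sum.
\eproof

Consider a solution as in Lemma \ref{Weights}. A constant $M$, depending only on $\mcO$, will be fixed below. By \eqref{W1} there is an integer $A\geq 1$ with $e^{M|\psi_j|}\le C2^{Aj/2}$. For an integer $s\ge0$ put
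\[
\rho_j=2^{(s+A/2)j}e^{-M\psi_j},\qquad\|f\|_*^2=\sum_j\|\rho_jP_jf\|^2_{L^2}.
\]
Then $C^{-1}\|f\|_{H^s}\le\|f\|_*\le C\|f\|_{H^{s+A}}$. By \eqref{W2}, and since $\lambda$ is Lipschitz, Lemma \ref{Schur} applies to both $\rho_j$ and $\rho_j/\tau_j$. Define the energy
\[
E(w)=\sum_j\int_\Sigma\rho_j^2\,e_j\,\omega,\qquad e_j=|\partial_tw_j|^2+|Xw_j|^2+\tau_j^{-2}|w_j|^2,\qquad w_j=P_jw.
\]

\begin{proposition}\label{Linear}
For each $s$ there is $l_s$ such that $\|bf\|_*\le C\|b\|_{C^{l_s}}\|f\|_*$ and, for all smooth $w$,
\begin{gather}
\|w\|_*^2+\|w_t\|_*^2+\sum_I\|X_Iw\|_*^2\le CE(w)\le C'\|(w,w_t)\|^2_{H^{s+A+1}},\label{E1}\\
\frac{d}{dt}E(w)\le C\big(E(w)+\|Lw\|_*^2+\|\Gamma w\|_*^2\big).\label{E2}
\end{gather}
The constants depend only on $s$, $\mcO$ and the $C^{l_s}$ norm of the state. The same holds for the scalar operator $\partial_t^2-\sum X_IX_I$, with $\Gamma$ omitted.
\end{proposition}

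\bproof The product bound and \eqref{E1} follow from Lemma \ref{Schur} and the identity $P_jX_Iw=X_Iw_j+[P_j,X_I]w$.

Fix $j$, and write $u=w_j$ and $q_K=q_K(u)$. From \eqref{L} and \eqref{Gamma},
\begin{align*}
\tfrac12\partial_t\big(|u_t|^2+|Xu|^2\big)={}&\sum_IX_I\lr{u_t}{X_Iu}-\sum_{K,i}X_{Ki}(q_Ku^i_t)\\
&+\lr{u_t}{Lu}+\sum_Kq_K\Gamma_Ku+\mathcal R,
\end{align*}
where
\[
\mathcal R=\sum_I\lr{X_Iu}{(\partial_tX_I)u}+\sum_{K,i}q_K\{x^K,v^i,u^i\}-2\sum_{K,i,i'}u^i_t\{x^K,X_{Ki'}x^i,u^{i'}\}.
\]
Each $\partial_tX_I$ is a sum of fields $\pm\{x^K,v^i,\cdot\}$. We apply \eqref{Levi} with $\epsilon=2^{-j}$, and use that $\tau_j$ is Lipschitz in $t$. This gives
\[
2|\mathcal R|+|\partial_t(\tau_j^{-2}|u|^2)|\le C_0\big(\tau_j^{-1}e_j+\tau_j^{-2}|2^{-j}du|^2\big),
\]
where $C_0$ depends only on $\mcO$. Multiply the identity by $2\rho_j^2$, integrate by parts and use \eqref{Flux}. We obtain
\begin{align*}
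\frac d{dt}\int\rho_j^2e_j\le{}&\int\rho_j^2\Big(\frac{C_0}{\tau_j}-2M(\partial_t\psi_j-|X\psi_j|)\Big)e_j\\
&+C\int\rho_j^2\big(e_j+\tau_j^{-2}|2^{-j}dw_j|^2+|Lw_j|^2+|\Gamma w_j|^2\big).
\end{align*}
We now fix $M=C_0/c$. By \eqref{W1} the first integral is nonpositive. The remaining constants are allowed to depend on $M$.

Sum over $j$. By Lemma \ref{Schur} for the weights $\rho_j/\tau_j$, the terms containing $dw_j$ add up to at most $CE(w)$. It remains to commute $P_j$ with $L$ and $\Gamma$. If $X,X'$ are any two of the $X_I$, then
\[
[P_j,XX']=[P_j,X]X'+[P_j,X']X+[X,[P_j,X']].
\]
Thus $[P_j,L]w$ and $[P_j,\Gamma]w$ are sums of dyadic operators applied to $w$, $w_t$ and the $X_Iw$. By Lemma \ref{Schur} and \eqref{E1} they also contribute at most $CE(w)$. Only finitely many seminorms were used, and hence only finitely many derivatives of the state.
\eproof

\subsection{A nonlinear estimate}

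The loss of derivatives in Proposition \ref{Linear} does not accumulate when the equation is differentiated.

\begin{proposition}\label{Tame}
There is $l\ge3$, depending only on $\mcO$, such that every solution as in Lemma \ref{Weights} satisfies, for all $N\ge3$,
\[
\sup_t\|(x,v)(t)\|_{H^N}\le C\|(x,v)(0)\|_{H^{N+A+1}}.
\]
Here $C$ depends only on $N$, $\mcO$, $\|m\|_{C^{N+l}}$ and $\sup_t\|(x,v)(t)\|_{C^l}$.
\end{proposition}

\bproof Take $s=0$ and $l=l_0+A+2d+3$. Fix finitely many vector fields $Z_a$ spanning $T\Sigma$. Write $Z^\alpha$ for their products, and let $E_N=\sum_{|\alpha|\le N}E(Z^\alpha x)$.

By a \emph{monomial} we mean a product of at most $2d$, and at least one, spatial derivatives of components of $(x,v)$, each of order at most $N$ and of total order at most $N+2d$. It may have a coefficient built from fixed functions and at most $N+1$ derivatives of $m$. We claim that
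\begin{equation}\label{Mon}
\|\text{monomial}\|_*\le CE_N^{1/2}.
\end{equation}
If one factor has order greater than $N-A$, the others have order less than $A+2d$ and are bounded in $C^{l_0}$. Then \eqref{Mon} follows from the product bound and \eqref{E1}. Otherwise we estimate the $H^A$ norm. This leads to $L^2$ norms of products whose factors have orders $N_i\le N$, with $\sum N_i\le N+A+2d$. The factors with $N_i\le l$ are bounded. If two or more others remain, they satisfy $\sum(N_i-l)\le N-l$, and we apply the Gagliardo--Nirenberg--Moser inequality to the $l$-th derivatives of $(x,v)$. In every case the product is bounded by $C\|(x,v)\|_{H^N}\le CE_N^{1/2}$. This proves \eqref{Mon}.

Let $|\alpha|\le N$. Taking Lie derivatives of \eqref{Gauss} shows that $\Gamma Z^\alpha x$ is a sum of monomials.

Next apply $Z^\alpha$ to \eqref{Eq2}. A field $Z$ acts on a bracket by the Leibniz rule, with one extra term in which $m$ is replaced by $Zm-m\dv Z$. The terms where all the derivatives fall on a single copy of $x$ add up to $\mcN'(x)Z^\alpha x$ when $|\alpha|\geq 1$. Every other term is a sum of monomials, unless $|\alpha|=N$ and exactly $N-1$ derivatives fall on one entry of the inner bracket. In that case the remaining derivative alters only one of the two brackets. The term is therefore
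\[
\pm YX_IZ^\beta x^i\quad\text{or}\quad\pm X_IYZ^\beta x^i,\qquad|\beta|=N-1,
\]
where the vector field $Y$ involves at most two derivatives of $x$. Writing $Y=\sum b_aZ_a$, we see that it equals $\pm\sum b_aX_IZ_aZ^\beta x^i$ plus monomials. By \eqref{E1} its norm $\|\cdot\|_*$ is at most $CE_N^{1/2}$.

Now \eqref{E2} gives $\frac d{dt}E_N\le CE_N$, and the result follows from \eqref{E1}.
\eproof

\subsection{Existence, uniqueness and stability}

\begin{proposition}\label{WP}
Theorem \ref{Main2} holds for states and solutions in place of Cauchy data and membranes, and the data may be prescribed at any time of the interval. A smooth finite dimensional family of nearby states generates a smooth family of solutions.
\end{proposition}

\bproof By time reversal it suffices to solve forward.

\emph{Existence.} Let $\iota:\Sigma\to\RR^{n'}$ be an embedding. Regard $\bar U$ as a state in $\RR^{n+n'}$, where it is still supersonic, and take $\mcO$ and $l$ accordingly. Choose a closed $C^l$-ball $\mathcal B\subset\mcO$ centered at $\bar U$. Let $(m,x_0,v_0)$ be a state in $\RR^n$ which is close to $\bar U$ in $C^{l'}$, with $l'$ large. The case $m\equiv0$ is trivial, so let $m>0$.

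For small $\epsilon>0$, the state $(m,(x_0,\epsilon\iota),(v_0,0))$ is immersed. By Lemma \ref{Classical} it generates an immersed solution $(x^\epsilon,\epsilon\zeta^\epsilon)$, which we take to be inextendible. The components of $\zeta^\epsilon$ solve $\zeta_{tt}=\sum X_IX_I\zeta$ with data $(\iota,0)$.

As long as $t\le1$ and the state stays in $\mathcal B$, Proposition \ref{Tame} bounds each of its Sobolev norms, uniformly in $\epsilon$, in terms of finitely many derivatives of the data. If $l'$ is large enough, the equation then bounds the time derivative of the state in $C^l$. Proposition \ref{Linear} with $s=d+1$ bounds $\zeta^\epsilon_t$ in $C^1$. These two bounds depend neither on $\epsilon$ nor on the data.

Hence there is $T>0$, depending only on $\bar U$, such that up to time $T$ the state stays inside $\mathcal B$ and $d\zeta^\epsilon$ stays uniformly injective. If the solution ended before time $T$, it would converge smoothly to an immersed state, and Lemma \ref{Classical} would extend it. So it exists on $[0,T]$. As $\epsilon\to0$, a subsequence converges smoothly to a solution in $\RR^n$ with the given data. Its states lie in $\mcO$, and it obeys the same bounds.

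\emph{Differences.} Let $x$ be a solution with states in $\mcO$, and let $x'$ be any other solution, with coefficient $m'$. Put $w=x'-x$ and $W=(w,w_t)$. Apart from terms containing $m'-m$, both $Lw$ and $\Gamma w$ are at least quadratic in $W$. With $s'=s+A+d+2$, interpolation gives
\begin{align*}
\|Lw\|_*+\|\Gamma w\|_*&\le C\big(\|W\|^2_{H^{s'}}+\|m'-m\|_{C^{s'}}\big)\\
&\le C\big(\|W\|_{L^2}\|W\|_{H^{2s'}}+\|m'-m\|_{C^{s'}}\big).
\end{align*}
By Proposition \ref{Linear} and Gronwall's inequality,
\[
\|W(t)\|_{H^s}\le C\big(\|W(0)\|_{H^{s+A+1}}+\|m'-m\|_{C^{s'}}\big),
\]
where $C$ depends on finitely many derivatives of the two solutions. This proves uniqueness. Together with the bounds of the first step, it proves \eqref{Lip} for data near $\bar U$ and a short time. The states of a supersonic solution on a compact interval form a compact set, so finitely many such steps prove part (b).

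\emph{Parameters.} Difference quotients $w$ with step $h$ satisfy $Lw=O(h)$ and $\Gamma w=O(h)$ in every $H^s$. By Proposition \ref{Linear} they converge smoothly, locally uniformly in the parameters. Each higher derivative in the parameters solves a system $Lw=f$, $\Gamma w=f'$ whose right sides are built from lower derivatives. The same argument therefore applies by induction.
\eproof

To finish the proof of Theorem \ref{Main2}, we check that \eqref{Gauge} is preserved. Suppose that it holds at $t=0$, and put $f=\frac12\int_0^t(|v|^2+J^2-1)\,dt$. By \eqref{Prop}, $df=\lr v{dx}$ and $f_{tt}=\sum X_IX_If$. Since $f$ has zero data, Proposition \ref{Linear} gives $f=0$.

\subsection{Stable collapse}

\begin{lemma}\label{Persist}
Let $n=d+1$. Let $x$ be a supersonic solution satisfying \eqref{Gauge}, possibly with $m\equiv0$, which is singular at an interior point $(t_0,\sigma_0)$. Given $\eta>0$, every membrane sufficiently $C^2$-close to $x$ is singular at $(t,\sigma_0)$ for some $t$ with $|t-t_0|<\eta$.
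\end{lemma}

\bproof We work at $\sigma_0$, with $B_\kappa$ as in Lemma \ref{Weights}. At time $t_0$, the form $\partial_tB_\kappa$ is positive definite on $\ker B_\kappa\neq 0$. For small $\eta$ the forms $B_\kappa(t_0\pm\eta)$ are thus nondegenerate, with different signatures. The same is true for nearby membranes, so their $B_\kappa$ degenerates in between.

Now $B_\kappa=\lr{dx}{|v|d\nu+\kappa\,dx}$, and both factors map $T_{\sigma_0}\Sigma$ to the $d$-dimensional space $\nu^\perp$. The second factor is invertible at $t_0$. Indeed, a vector in its kernel lies in $\ker B_\kappa=\ker dx$, hence in $\ker dv$, and so is zero. This factor stays invertible nearby. So $B_\kappa$ degenerates only where $dx$ does.
\eproof

\noindent{\bf Proof of Theorem \ref{Main1}.} At time $T_i$ the round solution has $dx=0$ and $v=\pm\sigma$, so it is supersonic. Theorem \ref{Main2} gives a unique membrane on $[0,T]$, as close to it in $C^3$ as we wish. Away from the $T_i$ its slices are embedded and strictly convex.

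For the round solution, $B=0$ and $\partial_tB$ is the round metric at time $T_i$. Hence, for the perturbed membrane and on a short interval around $T_i$, the form $B$ increases strictly from negative to positive definite. On this interval $d\nu$ is invertible onto $\nu^\perp$, so $\ker B=\ker dx$.

Let $t^-$ be the first time at which $B$ is not everywhere negative definite. Let $t^+\ge t^-$ be the last time at which it is not everywhere positive definite. On an immersed slice, $B$ is a nondegenerate multiple of the second fundamental form. It is definite at a point farthest from the origin, and hence everywhere. So the slice is singular exactly for $t\in[t^-,t^+]$. At the other times it is embedded and strictly convex by Hadamard's theorem.
\eproof

\begin{corollary}\label{Fast}
Let $x_0:\Sigma\to\RR^{d+1}$ be any immersion, with unit normal $\nu$, and let $T>0$. For $c<1$ close to $1$, the data with position $x_0$ and velocity $c\nu$, and all nearby data, generate supersonic membranes on $[0,T]$. If the parallel hypersurfaces $x_0+t\nu$ have a focal point with $0<t<T$, these data belong to $\mcF$.
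\end{corollary}

\bproof The map $x_0+t\nu$ is a supersonic solution with $m\equiv0$. The data in question have $m=((1-c^2)/\det g)^{1/2}$, which tends to zero as $c\to1$. Apply Proposition \ref{WP} and Lemma \ref{Persist}.
\eproof

For at least one choice of $\nu$, a focal point with $t>0$ exists.

\section{Local structure of the singularities}

\subsection{Perturbations and generating functions}\label{ssec:Pert}

Let $x$ be a supersonic membrane on $[0,T]$ with regular data, and let $(t_0,\sigma_0)$ be singular. The map $(x,\nu)(t_0,\cdot)$ embeds a small closed ball $D$ around $\sigma_0$ into $\RR^n\times\Sphere^{n-1}$. The contact form $\lr\nu{dx}$ vanishes on its image.

Take finitely many contact vector fields defined near the image of $\sigma_0$. Cut off their Hamiltonians so that they vanish near the image of $\partial D$. Move $(x,\nu)|_D$ by their flows for small times $a_1,a_2,\dots$, keep $m$, and redefine $v=(1-J^2)^{1/2}\nu$ on $D$. This gives Cauchy data at time $t_0$. By Proposition \ref{WP} we obtain a smooth family of membranes $x_a$ on $[0,T]$ which equals $x$ at $a=0$. The operation applies to all nearby membranes as well. We may therefore compose finitely many such operations, based at different points.

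For the rest of this section let $n=d+1$. Let $r$ be the dimension of $\ker dx$ at $(t_0,\sigma_0)$. Choose Euclidean coordinates $(\xi,y,z)\in\RR^r\times\RR^{d-r}\times\RR$, centered at the image point, such that $v=\partial_z$ and $\im dx$ is the $y$-plane there. Write $\nu$ as a positive multiple of $(-p,-\tilde p,1)$. Since $d\nu$ maps $\ker dx$ isomorphically onto the $\xi$-plane, $(p,y)$ are coordinates on $\Sigma$ near $\sigma_0$. The function $F(t,p,y)=z-\lr p\xi$ satisfies
\begin{equation}\label{dF}
dF=-\lr\xi{dp}+\lr{\tilde p}{dy}+\big((1-J^2)(1+|p|^2+|\tilde p|^2)\big)^{1/2}dt.
\end{equation}
Thus the membrane is locally the discriminant $\{\Phi=\Phi_p=0\}$ of the family
\[
\Phi(p;t,\xi,y,z)=F(t,p,y)+\lr p\xi-z,
\]
and $J$ is a nowhere vanishing multiple of $\det F_{pp}$. The same chart serves for all nearby membranes.

Adding a multiple of a polynomial in $(p,y)$ to $F(t_0,\cdot)$ is a contact flow. The singular set is compact, so finitely many of these operations give a family $x_a$ with the following property.
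\begin{itemize}
\item[$(*)$] For small $a$, the singular set of $x_a$ is covered by finitely many fixed charts as above. At each point of these charts, the $6$-jet of $F$ in $(p,y)$ is a submersive function of $a$.
\end{itemize}

\subsection{Formation of swallowtails}

We now prove Theorem \ref{Main4}.

(a) Take data in $\mcF$ and a singular point at time $t_*$. Near this point $J$ has one sign for $t<t_*$, so its spatial differential vanishes at the point. If the kernel is a line, then $\beta=0$ in \eqref{ab}. Since $(x,v)$ is an immersion, the point is supersonic. Theorem \ref{Main2} continues the membrane past $t_*$, and together with Lemma \ref{Persist} it shows that $\mcF$ is open.

(b) Use the chart centered at a singular point at time $t_*$. At the center, $J$ and its spatial differential vanish. Also $\tilde p=0$ and $\tilde p_p=F_{yp}=-\xi_y=0$ there. By \eqref{dF},
\begin{equation}\label{Ftpp}
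F_{pp}=0\quad\text{and}\quad\partial_tF_{pp}={\rm Id}\quad\text{at the center}.
\end{equation}
Shrink the charts around such points. Then, for small $a$, the matrix $F_{pp}$ of $x_a$ is negative definite until the first singular time of $x_a$. At that time, the singular points correspond to maxima with value zero of
\[
h(t,p,y,u)=F_{pp}(u,u),\qquad u\in\Sphere^{r-1}.
\]

Let $d'$ be the differential in $(p,y,u)$. By $(*)$, the pair $(h,d'h)$ is a submersive function of $a$. By Sard's theorem, for almost every $a$ it is transverse to zero as a function of $(t,p,y,u)$. At a zero, transversality implies that the Hessian of $h$ in $(p,y,u)$ is nondegenerate. So the maxima are isolated, the kernel of $F_{pp}$ is a line, and its top eigenvalue has a nondegenerate maximum.

We have shown that, for a dense subset of $\mcF$, every first singular point has the following properties: $\ker dx$ is a line, and the spatial Hessian of $J$ is definite. There are finitely many such points. The properties are open, because the first singular points of a nearby membrane lie close to the given ones.

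Center the chart at such a point, now with $r=1$, and shift time so that $t_*=0$. By \eqref{Ftpp},
\[
F_{pp}=t-Q(p,y)+O(\varrho^3),\qquad\varrho=|t|^{1/2}+|p|+|y|,
\]
where $Q$ is a positive definite quadratic form. Since $\xi_p=-F_{pp}$ and $z_p=-pF_{pp}$, there are smooth functions $\xi_0,z_0$ such that
\begin{equation}\label{Profile}
\begin{aligned}
\xi&=\xi_0(t,y)-\int_0^p\big(t-Q(p',y)\big)\,dp'+O(\varrho^4),\\
z&=z_0(t,y)-\int_0^pp'\big(t-Q(p',y)\big)\,dp'+O(\varrho^5).
\end{aligned}
\end{equation}
The leading terms are self-similar, with $p,y\sim|t|^{1/2}$, $\xi-\xi_0\sim|t|^{3/2}$ and $z-z_0\sim t^2$. At $t=0$, the section $y=0$ has a singularity of order $4/3$.

Finally, $\Phi(\cdot\,;0)$ vanishes to order exactly four. The derivatives of $\Phi$ in $z,\xi,t$ at the origin are $-1$, $p$ and $1+p^2/2+O(p^3)$, which span $\RR[p]/(p^3)$. So $\Phi$ is a versal unfolding of an $A_3$ singularity. The discriminant of such an unfolding is carried by an ambient diffeomorphism to the product of a swallowtail and a Euclidean space \cite[Ch.~6]{BG}.

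(c) Here $\Phi$ is a family of functions of $r\le2$ variables with four parameters. We use the following facts from \cite[Parts II and III]{AGV}. Among $6$-jets with a critical point of value zero, those not of type $A_1,\dots,A_4$ or $D_4^\pm$ form a finite union of manifolds of codimension greater than $r+4$ in the space of all $6$-jets. A family whose jet map is transverse to one of the listed types is versal, and its discriminant is the standard front of that type. By $(*)$ and Sard's theorem, for almost every $a$ the jet map of $\Phi$ is transverse to all these manifolds. Its domain has dimension $r+4$, so it meets only the listed types. This completes the proof of Theorem \ref{Main4}.

\begin{remark}
In Theorem \ref{Main1} with $d=2$, every collapse contains a point where $dx=0$. Otherwise the kernel at the first singular time over each $\sigma$ would define a line field on $\Sphere^2$. So $D_4^\pm$ points do occur in a generic collapse. They correspond to the cuspidal vertices observed in \cite{BP}.
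\end{remark}

\subsection{Instability of subsonic edges}

We now prove Theorem \ref{Main3}. We construct rapidly decaying approximate solutions of $Lw'=0$ and pair them with variations of the membrane.

\emph{The model operator.} Choose an orthonormal basis of $\RR^{d+1}$ such that, at the subsonic point, $e_2,\dots,e_d$ span $\im dx$ and $e_{d+1}=v$. Use coordinates $\sigma=(s,y_2,\dots,y_d)$ centered at the point, with $y_a=x^a(0,\cdot)$ up to a constant and $\partial_s=k$ at the origin. Then $\mu=|ds\,dy|$ at the origin. From $\partial_kv\perp\im dx$ and $\lr v{\partial_sx}=0$ we get
\begin{equation}\label{xs}
\partial_sx=\ell\,e_1+O(|(t,\sigma)|^2),\qquad\partial_{y_a}x=e_a+O(|(t,\sigma)|),
\end{equation}
where $\ell=\alpha t+\beta s+\lr\gamma y$ for some vector $\gamma$. By \eqref{ab} we may assume that $\beta>|\alpha|$.

Put $(t,s,y)=h(T,S,Y)$, and from now on write $\ell=\alpha T+\beta S+\lr\gamma Y$. Taylor expansion of the coefficients gives
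\[
h^2e^{-iy_2/h^2}L\,e^{iy_2/h^2}\sim L_0+hL_1+h^2L_2+\cdots.
\]
For $j\ge1$, the $L_j$ are differential operators in $(S,Y)$ with coefficients polynomial in $(T,S,Y)$.

To justify this and to find $L_0$, we use \eqref{L} and \eqref{xs}. After conjugation, $hX_I$ tends to $\pm\partial_S$ for $I=(2,\dots,d)$, to $\pm i\ell$ for $I=(1,3,\dots,d)$, and to zero otherwise. For $K_0=(3,\dots,d)$, the limits of $hX_{K_01}$, $hX_{K_02}$ and $h^2\{x^{K_0},f,\cdot\}$ are, up to a common sign, $i\ell$, $-\partial_S$ and $i\partial_sf(0)$. For the other $K$, $h^2\{x^K,f,\cdot\}$ tends to zero. The linear part of $X_{K_0j}x^{j'}$ vanishes unless $\{j,j'\}=\{1,2\}$. With $G=W^1_S+i\ell W^2$, the result is
\begin{equation}\label{L0}
\begin{aligned}
(L_0W)^1&=W^1_{TT}-G_S-i\beta W^2,\\
(L_0W)^2&=W^2_{TT}-i\ell G+i\beta W^1,\\
(L_0W)^a&=W^a_{TT}\qquad(3\le a\le d),\\
(L_0W)^{d+1}&=(\partial_T^2-\partial_S^2+\ell^2)W^{d+1}.
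\end{aligned}
\end{equation}

In the unknowns $V=(W,W_T,G,W_S^{d+1},\ell W^{d+1})$, the equation $L_0W=f$ becomes
\begin{equation}\label{Sym}
V_T=A_1V_S+\ell A_2V+A_3V+(0,f,0,0,0).
\end{equation}
The matrices are constant, $A_1$ is Hermitian and $A_2$ is skew-Hermitian. Hence $L^2$ norms grow at most at a fixed exponential rate $C_1$, in either time direction. Applying a monomial in $S,Y,\partial_S,\partial_Y$ to \eqref{Sym} produces only commutator terms of lower degree. By induction on the degree, \eqref{Sym} is solvable in the Schwartz class, and every seminorm grows at the same rate $C_1$ up to a polynomial factor.

\emph{A decaying solution.} Let $b=(\beta^2-\alpha^2)^{1/2}$ and
\[
\Theta=-\frac{\ell^2}{2b}-\frac{\beta T+\alpha S}{\sqrt b},\qquad\mcI=\int_T^\infty e^\Theta\,dT'.
\]
Set
\[
W^1=b\,e^\Theta-\alpha\ell\,\mcI,\qquad W^2=-i\,b^{3/2}\mcI,\qquad W^a=0\quad(a\ge3).
\]
We have $\beta\Theta_T-\alpha\Theta_S=-b^{3/2}$, and so $\alpha\mcI_S=b^{3/2}\mcI-\beta e^\Theta$. This gives
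\[
G=-\alpha\big(\sqrt b\,e^\Theta+\beta\mcI\big),\qquad W^1_T=-\beta\sqrt b\,e^\Theta-\alpha^2\mcI,\qquad W^2_T=i\,b^{3/2}e^\Theta.
\]
Substitution in \eqref{L0} shows that $L_0W=0$. Moreover
\[
W(T,S,Y)=e^{-\theta T}W(0,S+\alpha T/\beta,Y),\qquad\theta=b^{3/2}/\beta,
\]
and $W(0,\cdot,Y)$ decays exponentially with all its derivatives, locally uniformly in $Y$. Let $W_0$ be $W$ times a cutoff function of $Y$. Since $L_0$ has no $Y$-derivatives, $L_0W_0=0$. The Schwartz seminorms of $W_0$ and $\partial_TW_0$ are $O(e^{-\theta T/2})$ for $T\ge0$.

Given $T_*\ge1$ and an integer $R$, solve
\[
L_0W_j=-\sum_{j'=1}^jL_{j'}W_{j-j'},\qquad1\le j<R,
\]
with zero Cauchy data at $T=T_*$. By the bounds for \eqref{Sym}, all seminorms of $W_j$ and $\partial_TW_j$ are $O(e^{C_2T_*})$ on $[0,T_*]$, where $C_2=C_1+1$ does not depend on $R$. Here and below, implied constants may depend on $R$ but not on $h$ or $T_*$. Let $\chi$ be a cutoff in the chart which equals one near the origin, and put
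\[
w'=\chi(\sigma)\,e^{iy_2/h^2}\sum_{j<R}h^jW_j.
\]
If $hT_*\le t_1$, then $h^2Lw'=O(h^Re^{C_2T_*})$ uniformly on $[0,hT_*]\times\Sigma$.

\emph{Variations of the data.} Choose $f_0\in C_c^\infty(\RR^d)$ with
\[
c_0:=-\int f_0\,\overline{\partial_TW^2_0}\,\big|_{T=0}\,dS\,dY\ne0,
\]
and let $f=e^{iy_2/h^2}f_0(\sigma/h)$. Let $\phi_\epsilon$ be the flow of the real or the imaginary part of $f\partial_{y_2}$. On the support of $f$, replace $(x,\nu)$ at $t=0$ by $(x,\nu)\circ\phi_\epsilon$, keep $m$, and redefine $v=(1-J^2)^{1/2}\nu$. This gives Cauchy data. Combining real and imaginary parts, their derivative at $\epsilon=0$ is
\begin{equation}\label{Var}
w(0)=f\,\partial_{y_2}x,\qquad w_t(0)=f\,\partial_{y_2}v-\frac{J^2}{|v|}\dv_\mu(f\partial_{y_2})\,\nu.
\end{equation}
Recall that $J$ vanishes at the origin. So, after removing the factor $e^{iy_2/h^2}$, the pair $(w(0),hw_t(0))$ is smooth in $(h,S,Y)$ up to $h=0$, where it equals $(f_0e_2,0)$.

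\emph{The contradiction.} Suppose that \eqref{Lip} holds in $C^2$ for all nearby data. For fixed $h$ and small $\epsilon$, the difference quotients $w$ of the corresponding membranes satisfy $\|w\|_{C^2}\le Ch^{-2l-2}$. Also $Lw\to0$ uniformly as $\epsilon\to0$. Consider
\[
\Omega(t)=h^{1-d}\int_\Sigma\big(\lr{w_t}{\overline{w'}}-\lr w{\overline{w'_t}}\big)\,d\mu.
\]
Since $\mcN'(x)$ is symmetric in $L^2(\mu)$, we have $\Omega'=h^{1-d}\int(\lr{Lw}{\overline{w'}}-\lr w{\overline{Lw'}})\,d\mu$. Integrate over $[0,hT_*]$ and let $\epsilon\to0$. At the final time only $W_0$ contributes to $w'$. Hence, for the data \eqref{Var},
\[
|\Omega(0)|\le Ch^{-N_0}\big(e^{-\theta T_*/2}+h^Re^{C_2T_*}\big),
\]
with $N_0\geq 1$ independent of $R$.

On the other hand, expansion in $h$ gives $\Omega(0)=\Pi(h)+O(h^Re^{C_2T_*})$. Here $\Pi$ is a polynomial of degree less than $R$. It depends on $T_*$, but $\Pi(0)=c_0$ does not. Every such polynomial satisfies $|\Pi(0)|\le C_R\max_{[h_0,2h_0]}|\Pi|$ for all $h_0>0$. Take $h_0=e^{-\theta T_*/(4N_0)}$ and fix $R$ with $(R-N_0)\theta>4N_0C_2$. Letting $T_*\to\infty$ gives $c_0=0$. This contradiction proves Theorem \ref{Main3}.

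\begin{remark}
Subsonic membranes exist. The rotating string with two cusps in \cite[Section 3.1]{NT} has $|\alpha|=1$ and $|\beta|=2$. Revolve its initial data about a distant axis, with $m$ the reciprocal of the distance to the axis. This gives analytic subsonic data on a torus in $\RR^3$. The Cauchy--Kovalevskaya theorem gives a solution, and \eqref{Gauge} is preserved by \eqref{Prop} and analytic uniqueness.
\end{remark}

\appendix
\section{Regular membranes in high codimension}

\begin{theorem}\label{Codim}
{\rm(a)} Let $n\ge2d+2$. Among the regular data which generate supersonic membranes on $[0,T]$, those whose membranes have no singular points form an open dense set.

{\rm(b)} Let $d+1\le n\le2d+1$. There is a nonempty open set of regular data on $\Sphere^d$ whose membranes develop supersonic singularities.
\end{theorem}

\bproof Near the singular set, consider the map $(t,\sigma,k)\mapsto\partial_kx$, where $k$ is a unit tangent vector. It is a section of the bundle $\nu^\perp$, of rank $n-1$, over a manifold of dimension $2d$. Its zeros lie exactly over the singular points.

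(a) Openness follows from Theorem \ref{Main2}. If $H$ is homogeneous of degree one on $\RR^n\setminus\{0\}$, then $(x,\nu)\mapsto(x+a\nabla H(\nu),\nu)$ is a contact flow. It changes $\partial_kx$ by $a\nabla^2H(\nu)\,\partial_k\nu$. At a zero we have $\partial_k\nu\ne0$, and $\nabla^2H(\nu)$ can be any symmetric endomorphism of $\nu^\perp$. By compactness, Section \ref{ssec:Pert} provides a family $x_a$ for which the section is transverse to zero jointly in $(a,t,\sigma,k)$. For almost every $a$ it is then transverse in $(t,\sigma,k)$. Since $n-1>2d$, it has no zeros.

(b) Let $y_0:\Sphere^d\to\RR^{d+1}$ be an ellipsoid with inner normal $\nu_0$. Let $k(\sigma)$ be the direction of a principal curvature which is simple near some point $\sigma_0$. Since $n-d-1\le d$, we can choose $z:\Sphere^d\to\RR^{n-d-1}$ such that $\partial_{k(\sigma)}z$ vanishes at $\sigma_0$ and is a submersion there. The map $(y_0+t\nu_0,z)$ is a supersonic solution with $m\equiv0$.

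The $\nu_0^\perp$-component of its section vanishes transversally on the $d$-manifold where $k=k(\sigma)$ and $t$ is the corresponding radius of curvature. On that manifold, the remaining component vanishes transversally at $\sigma_0$. A transverse zero persists under perturbation. By Proposition \ref{WP}, for $c<1$ close to $1$, all data near the position $(y_0,z)$ and the velocity $c(\nu_0,0)$ develop supersonic singularities.
\eproof

By part (a), every supersonic membrane with regular data on $[0,T]$ is a smooth limit of immersed timelike maximal submanifolds of a larger Minkowski spacetime. In particular, the continuation in Theorem \ref{Main1} is determined by classical solutions.

\begin{thebibliography}{99}

\bibitem{AAI} P. Allen, L. Andersson and J. Isenberg, \emph{Timelike minimal submanifolds of general co-dimension in Minkowski space time}, J. Hyperbolic Differ. Equ. 3 (2006), 691--700.

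\bibitem{AAR} P. T. Allen, L. Andersson and A. Restuccia, \emph{Local well-posedness for membranes in the light cone gauge}, Comm. Math. Phys. 301 (2011); arXiv:0910.1488.

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of Differentiable Maps}, Vol.~I, Birkh\"auser, 1985.

\bibitem{BMP} H. Bahouri, A. Marachli and G. Perelman, \emph{Blow-up dynamics for the hyperbolic vanishing mean curvature flow of surfaces asymptotic to a Simons cone}, J. Eur. Math. Soc. 23 (2021).

\bibitem{BHNO} G. Bellettini, J. Hoppe, M. Novaga and G. Orlandi, \emph{Closure and convexity results for closed relativistic strings}, Complex Anal. Oper. Theory 4 (2010).

\bibitem{BP} J. J. Blanco-Pillado, M. Elley, F. Ferrer, A. Garc\'ia Mart\'in-Caro, D. Jim\'enez-Aguilar, O. Pujol\`as and J. S. Valbuena-Berm\'udez, \emph{Cuspidal singularities in collapsing domain walls}, arXiv:2605.22974.

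\bibitem{Brendle} S. Brendle, \emph{Hypersurfaces in Minkowski space with vanishing mean curvature}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{BG} J. W. Bruce and P. J. Giblin, \emph{Curves and Singularities}, 2nd ed., Cambridge University Press, 1992.

\bibitem{CL} L. Cai and J. Liu, \emph{Formation of singularities for the relativistic membrane equation with radial symmetry}, arXiv:2508.07895.

\bibitem{CDR} M. Cicognani, D. Del Santo and M. Reissig, \emph{A dyadic decomposition approach to a finitely degenerate hyperbolic problem}, arXiv:math/0508644.

\bibitem{CJS} F. Colombini, E. Jannelli and S. Spagnolo, \emph{Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time}, Ann. Scuola Norm. Sup. Pisa 10 (1983).

\bibitem{EH} J. Eggers and J. Hoppe, \emph{Singularity formation for time-like extremal hypersurfaces}, Phys. Lett. B 680 (2009), 274--278.

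\bibitem{EHHS} J. Eggers, J. Hoppe, M. Hynek and N. Suramlishvili, \emph{Singularities of relativistic membranes}, Geom. Flows 1 (2015), 17--33.

\bibitem{Hoppe95} J. Hoppe, \emph{Conservation laws and formation of singularities in relativistic theories of extended objects}, arXiv:hep-th/9503069.

\bibitem{Hoppe} J. Hoppe, \emph{Relativistic membranes}, J. Phys. A 46 (2013), 023001.

\bibitem{IP} V. Ivrii and V. Petkov, \emph{Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed}, Russian Math. Surveys 29 (1974).

\bibitem{JNO} R. L. Jerrard, M. Novaga and G. Orlandi, \emph{On the regularity of timelike extremal surfaces}, Commun. Contemp. Math. 17 (2015); arXiv:1211.3162.

\bibitem{Lindblad} H. Lindblad, \emph{A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time}, Proc. Amer. Math. Soc. 132 (2004).

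\bibitem{Milbredt} O. Milbredt, \emph{The Cauchy problem for membranes}, Ph.D. thesis, Freie Universit\"at Berlin, 2008.

\bibitem{NT} L. Nguyen and G. Tian, \emph{On smoothness of timelike maximal cylinders in three-dimensional vacuum spacetimes}, Classical Quantum Gravity 30 (2013); arXiv:1201.5183.

\bibitem{NO} N. K. Nielsen and P. Olesen, \emph{An unstable Yang--Mills field mode}, Nuclear Phys. B 144 (1978).

\bibitem{Taylor} M. E. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.

\bibitem{Wong} W. W. Y. Wong, \emph{Singularities of axially symmetric time-like minimal submanifolds in Minkowski space}, J. Hyperbolic Differ. Equ. 15 (2018); arXiv:1607.06846.

\bibitem{Yan} W. Yan, \emph{Nonlinear stability of explicit self-similar solutions for the timelike extremal hypersurfaces in $\RR^{1+3}$}, arXiv:1907.01126.

\end{thebibliography}

\end{document}
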